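# Interior bubbling for the critical Lin–Ni–Takagi problem with large parameter

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study positive solutions of $\Delta u-\lambda u+u^{\frac{n+2}{n-2}}=0$ in a smooth bounded domain of $\mathbb R^n$, under Neumann conditions, whose energy stays bounded as $\lambda\to+\infty$. We show that such solutions can blow up at an interior point when $n=3,4,5$, and never when $n\ge6$. Every interior blow-up point is a critical point of a weighted distance to the boundary blow-up points. Conversely, a bubble can be placed at each stable critical point of the distance generated by stable critical points of the mean curvature. In strictly convex domains we find the least energy at which interior blow-up can occur and the configurations that attain it.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$, $n\ge3$, be a smooth bounded domain and let $p=\frac{n+2}{n-2}$. We consider, for large $\lambda$,
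$$\Delta u-\lambda u+u^p=0,\quad u>0\ \text{ in }\Omega,\qquad \partial_\nu u=0\ \text{ on }\partial\Omega. \tag{1.1}$$
If $p$ is replaced by a subcritical exponent, least energy solutions have one peak on the boundary [LNT, NT]. Other solutions have any prescribed number of interior peaks, whose positions are governed by the distance to $\partial\Omega$ [GW, GPW].

At the critical exponent, peaks are modelled on the bubbles
$$U_{\mu,x}(y)=\alpha_n\Big(\frac{\mu}{\mu^2+|y-x|^2}\Big)^{\frac{n-2}2},\qquad \alpha_n=(n(n-2))^{\frac{n-2}4},$$
all of which have the same energy $E=\int_{\mathbb R^n}U_{\mu,x}^{p+1}$. Boundary bubbling is governed by the mean curvature $H$ of $\partial\Omega$; see [APY, R1, GL]. We normalize $H=1$ on the unit sphere.

Let $u_j$ be solutions with $\lambda_j\to\infty$ and bounded energy $\int_\Omega u_j^{p+1}$. By concentration-compactness and small energy regularity, a subsequence satisfies
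$$u_j^{p+1}dx\rightharpoonup\sum_{z\in S}m_z\delta_z,\qquad u_j\to0\ \text{ locally uniformly in }\overline\Omega\setminus S. \tag{1.2}$$
The *blow-up set* $S$ is finite and nonempty, with $m_z\ge E$ at interior points and $m_z\ge E/2$ at boundary points.

Can $S$ contain an interior point? It cannot consist of interior points only [CNY, R1, R2], and Esposito [E] proved that $S\subset\partial\Omega$ when $n\ge7$. Del Pino, Musso, Román and Wei [DMRW] found interior bubbles in dimension three as $\lambda$ tends to a finite value; see [BCP, Wu] for later work at finite $\lambda$. For $\lambda\to\infty$ and $n=3,4,5$, Wei and Yan [WY] and Wang and Wei [WW] placed an interior bubble on top of a layer along the whole boundary. Their solutions have energy of order $\lambda^{(n-1)/2}$.

For bounded energy the question remained open when $3\le n\le6$. The answer is sometimes quoted as negative, for instance for $n=3$ in [DMRW]. We prove that it is positive exactly when $n\le5$. Below, *strictly convex* means that all principal curvatures are positive.

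**Theorem 1.** *(a) If $n\ge6$, then $S\subset\partial\Omega$ for every sequence of bounded energy.*

*(b) Let $n\in\{3,4,5\}$ and assume one of the following:*

1. *$\Omega=-\Omega$ and $0\in\Omega$;*
2. *$\Omega$ is strictly convex and $n=4$ or $5$;*
3. *$\Omega$ is strictly convex, $n=3$, and $\frac1{\min H}-\frac1{\max H}$ is smaller than the distance between the sets $\{H=\min H\}$ and $\{H=\max H\}$.*

*Then for every large $\lambda$, Problem (1.1) has a solution*
$$u_\lambda=U_{\mu_1,P_\lambda}+U_{\mu_2,Q_\lambda}+U_{\mu_3,\xi_\lambda}+o(1)\quad\text{in }L^{p+1}(\Omega),$$
*where $\mu_i\to0$, the points $P_\lambda,Q_\lambda\in\partial\Omega$ stay apart, and $\xi_\lambda$ stays in a compact subset of $\Omega$. Its energy tends to $2E$.*

To describe the position of the interior point, we assign to each $P\in\partial\Omega$ with $H(P)>0$ the weight
$$a(P)=\frac1{H(P)}\ \text{ if }n=3,\qquad a(P)=0\ \text{ if }n=4,5 .$$

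**Corollary 1.** *Let $\Omega$ be strictly convex and $n\in\{3,4,5\}$. An interior blow-up point $\xi$ lies in the convex hull of $S\cap\partial\Omega$, and the limit energy is at least $2E$. If it equals $2E$, then $S=\{P,Q,\xi\}$, where $P,Q$ are critical points of $H$ and*
$$|a(P)-a(Q)|<|P-Q|,\qquad \xi\in[P,Q],\qquad a(P)+|\xi-P|=a(Q)+|\xi-Q| . \tag{1.3}$$
*Conversely, if $P,Q$ are nondegenerate critical points of $H$ and (1.3) holds, then for every large $\lambda$ there is a solution, and these solutions have $S=\{P,Q,\xi\}$ and limit energy $2E$.*

In the unit ball of $\mathbb R^3$, for example, there are solutions with two antipodal bubbles of height $e^{(1+o(1))\sqrt\lambda}$ and a bubble of height $e^{(2+o(1))\sqrt\lambda}$ at the center.

The idea that an exponentially small background can sustain a bubble when $n\le5$ comes from [WY, WW]. Here the background is produced by finitely many boundary bubbles, so the terms that fix the interior bubble are far smaller than the errors in any expansion of the energy. We therefore perform the reduction in a norm that measures *relative* errors, and we read the reduced equations from local Pohozaev identities.

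The general results, valid in arbitrary domains, are Theorems 2 and 3 in §2. Necessary conditions are proved in §3. The reduction occupies §4 and §5, and §6 completes the proofs.

## 2. Statement of the main results and properties of Green's function

We write $\varepsilon=\lambda^{-1/2}$ and let $d(x,y)$ be the length of a shortest path in $\overline\Omega$. We omit sequence indices and pass to subsequences freely. The notation $A\asymp B$ means $C^{-1}B\le A\le CB$.

Let $P_1,\dots,P_m\in\partial\Omega$ be distinct and let $a_j\in\mathbb R$. We call
$$\psi(x)=\min_j\{a_j+d(x,P_j)\},\qquad\text{where }\ |a_i-a_j|<d(P_i,P_j)\ \text{ for }i\ne j, \tag{2.1}$$
a *distance function* with *sources* $P_j$ and *weights* $a_j$. For $x\in\Omega$ and $0<s<\operatorname{dist}(x,\partial\Omega)$, put
$$D_\psi(x)=\{\omega\in S^{n-1}:\psi(x+s\omega)=\psi(x)-s\}.$$
This is the set of initial directions of shortest paths to the sources that realize the minimum. It is nonempty, independent of $s$, and upper semicontinuous in $(x,a_j,P_j)$.

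Following [GS], we call $\xi\in\Omega$ *critical* if $0\in\operatorname{conv}D_\psi(\xi)$. In that case
$$\psi(x)<\psi(\xi)+d(x,\xi)\qquad\text{for all }x\ne\xi . \tag{2.2}$$
Indeed, shortest paths have no corners in $\Omega$, so equality would force $D_\psi(\xi)$ to be a single direction.

On a punctured neighborhood of an isolated critical point, a partition of unity gives a continuous field $X$ with $X(x)\cdot\omega>0$ for all $\omega\in D_\psi(x)$. The degree of $X$ on small spheres does not depend on the choice of $X$. We call it the *index*.

**Theorem 2.** *Let $u_j$ satisfy (1.2). Along a subsequence there are constants $k_j$ and a distance function $\psi$, with sources in $S\cap\partial\Omega$, such that*
$$-\varepsilon_j\log u_j-k_j\to\psi\quad\text{locally uniformly in }\overline\Omega\setminus S .$$
*Moreover:*

*(a) If $n\ge6$, then $S\cap\Omega=\emptyset$.*

*(b) Every point of $S\cap\Omega$ is a critical point of $\psi$.*

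*(c) If $n\le5$ and $P$ is a source with $m_P=E/2$, then $\nabla H(P)=0$ and $H(P)\ge0$. If $H(P)>0$, then $k_j+\psi(P)\to a(P)$.*

Part (a) is Theorem 1(a). Part (c) concerns sources that carry one bubble; we do not classify sources that carry several. For the converse, set $\gamma=1$ if $n=3,4$ and $\gamma=3$ if $n=5$.

**Theorem 3.** *Let $n\in\{3,4,5\}$. Let $P_1,\dots,P_m$ be isolated critical points of $H$ of nonzero index, with $H(P_j)>0$, such that the weights $a_j=a(P_j)$ satisfy (2.1). Let $\xi_1,\dots,\xi_k\in\Omega$ be distinct isolated critical points of $\psi$ of nonzero index. Then for every large $\lambda$, Problem (1.1) has a solution*
$$u_\lambda=\sum_{i=1}^{m+k}U_{\mu_i,x_i}+o(1)\quad\text{in }L^{p+1}(\Omega),$$
*with $\mu_i\to0$, $x_j\in\partial\Omega$ for $j\le m$, and*
$$x_j\to P_j,\quad x_{m+l}\to\xi_l,\quad \varepsilon\log\mu_j^{-\frac{n-2}2}\to a(P_j),\quad \varepsilon\log\mu_{m+l}^{-\frac{n-2}2}\to\gamma\psi(\xi_l).$$

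**Proof of Corollary 1.** In a convex domain, $D_\psi(\xi)$ consists of directions pointing straight at sources. By Theorem 2(b), $\xi$ is a convex combination of at least two sources, so the limit energy is at least $E+2\cdot E/2$. In the case of equality there are exactly two sources, each of mass $E/2$. Theorem 2(c) then gives (1.3) and $\nabla H(P)=\nabla H(Q)=0$.

For the converse, $\xi$ is the only critical point of $\psi$. Write $x=\xi+te+y$, with $e=(P-Q)/|P-Q|$ and $y\perp e$. On the boundary of a small cylinder $\{|t|\le\rho,\ |y|\le\rho\}$, every $\omega\in D_\psi(x)$ satisfies
$$\pm\,\omega\cdot e>0\ \text{ if }t=\pm\rho,\qquad \omega\cdot y<0\ \text{ if }|y|=\rho . \tag{2.3}$$
The index is therefore that of $te-y$, which is $\pm1$, and Theorem 3 applies. ∎

**Remark.** Let $n=4,5$, let $\Omega$ be strictly convex, and let $P_1,\dots,P_m$ be nondegenerate critical points of $H$. The closed ball whose diameter is an edge of a minimal spanning tree of these points contains no third point $P_l$. Theorem 3 thus gives solutions that blow up at the $m-1$ midpoints of the edges.

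We now turn to the linear equation. After dilation by $1/\varepsilon$, the domains are uniformly smooth and converge locally to $\mathbb R^n$ or a half-space. Harnack's inequality and elliptic estimates therefore hold with uniform constants at all scales up to $R\varepsilon$, for each fixed $R$.

**Lemma 2.1.** *Let $h>0$ and $\lambda\to\infty$.*

*(a) Suppose $\Delta h=(1+o(1))\lambda h$ in $\Omega\cap B(x,R\varepsilon)$, with $R\to\infty$ and $\partial_\nu h=0$ on $\partial\Omega$. Then $\varepsilon|\nabla h(x)|\le(1+o(1))h(x)$.*

*(b) Suppose that, in a fixed ball around $x_0\in\Omega$, we have $|\Delta h-\lambda h|\le e^{-c/\varepsilon}h$ with $c>0$, and $-\varepsilon\log h-k\to\psi$ uniformly, for constants $k$ and a distance function $\psi$. If $x\to x_0$, then all limits of $\varepsilon\nabla h(x)/h(x)$ lie in $\operatorname{conv}D_\psi(x_0)$.*

*Proof.* Let $\Phi(t)=\int_{S^{n-1}}e^{t\omega_1}d\omega$, so that $\Phi'/\Phi\to1$ at infinity. If $\Delta h=\lambda h$ in $B(x,s)$, projection on the spherical harmonics of degrees $0$ and $1$ gives
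$$\varepsilon\frac{\nabla h(x)}{h(x)}=\frac{\Phi(s/\varepsilon)}{\Phi'(s/\varepsilon)}\;\frac{\int\omega\,h(x+s\omega)\,d\omega}{\int h(x+s\omega)\,d\omega}. \tag{2.4}$$
In (a), the functions $h(x+\varepsilon\,\cdot)/h(x)$ converge in $C^1_{loc}$ to a positive solution of $\Delta h=h$, which is entire after an even reflection. Letting $s\to\infty$ in (2.4) gives $|\nabla h|\le h$ for the limit.

In (b), fix a small $s<c/2$. Then $\max_{B(x,s)}h\le e^{(s+o(1))/\varepsilon}h(x)$. Replacing $h$ by the exact solution with the same values on $\partial B(x,s)$ thus changes $h(x)$ and $\nabla h(x)$ by $o(h(x))$. The probability measures in (2.4) concentrate where $\psi(x_0+s\omega)$ is minimal, which is on $D_\psi(x_0)$. ∎

Let $G=G_\lambda$ be the Neumann Green function of $-\Delta+\lambda$, and write $G*g=\int_\Omega G(\cdot,y)g(y)\,dy$. The fundamental solution in $\mathbb R^n$ is $\Gamma(x)=c_n|x|^{2-n}\Theta(|x|/\varepsilon)$, where $\Theta(0)=1$. For $n=3$, $\Theta(t)=e^{-t}$. We use the classical local behavior
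$$G(x,y)\asymp|x-y|^{2-n},\qquad G(x,P)=(2+o(1))\Gamma(x-P), \tag{2.5}$$
valid for $|x-y|\le R\varepsilon$, $|x-P|\le R\varepsilon$ and $P\in\partial\Omega$. By elliptic estimates, the second relation may be differentiated once in $x$, with error $o(|x-P|^{1-n})$.

**Lemma 2.2.** *For each $\theta\in(0,1)$ and all large $\lambda$,*
$$C^{-1}e^{-(1+\theta)d(x,y)/\varepsilon}\le|x-y|^{n-2}G(x,y)\le Ce^{-(1-\theta)d(x,y)/\varepsilon}, \tag{2.6}$$
$$G(x,y)\le Ce^{(1+\theta)d(y,z)/\varepsilon}G(x,z)\qquad\text{if }|x-y|\ge\min\{\varepsilon,\tfrac12|x-z|\}. \tag{2.7}$$

*Proof.* Let $g=\mathbf 1_{B(y,\varepsilon)}$, $v=G*g$ and $\varphi=(1-\theta/2)d(\cdot,y)/\varepsilon$. Testing with $e^{2\varphi}v$ gives
$$\int|\nabla(e^\varphi v)|^2+(\lambda-|\nabla\varphi|^2)e^{2\varphi}v^2=\int e^{2\varphi}gv,$$
so $\|e^\varphi v\|_2\le C\varepsilon^{2+n/2}$. If $|x-y|\ge4\varepsilon$, Harnack's inequality gives $v\asymp\varepsilon^nG(x,y)$ on $B(x,\varepsilon)$. Together with (2.5), this proves the upper bound in (2.6).

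By Lemma 2.1(a), $\varepsilon|\nabla\log G(x,\cdot)|\le1+\theta$ outside $B(x,R\varepsilon)$, for a suitable fixed $R$. Integrating along a shortest path from $y$ to $z$, and using (2.5) inside that ball, gives (2.7). The lower bound in (2.6) follows from (2.5) and from (2.7) with $|x-y|=\varepsilon$. ∎

In particular $G+|\nabla_xG|\le C|x-y|^{1-n}$.

## 3. Necessary conditions

The first lemma needs neither an energy bound nor a boundary condition.

**Lemma 3.1.** *Let $n\ge6$ and let $B$ be a fixed ball. Suppose $u>0$ solves $\Delta u-\lambda u+u^p=0$ in $B$ and in a fixed neighborhood of $\partial B$, and that $u\le1$ in this neighborhood. If $\lambda$ is large, then $u\le1$ in $B$.*

*Proof.* Center $B$ at $0$. Monotone iteration between $0$ and $\min\{u,1\}$ gives a solution $\bar u$ in $B$ with $0<\bar u\le\min\{u,1\}$ and $\bar u=u$ on $\partial B$.

We claim that $|\nabla\bar u|\le C\bar u/\varepsilon$ in $B$. At distance at least $\varepsilon$ from $\partial B$, this follows from Harnack's inequality. Near $x\in\partial B$, at scale $\varepsilon$, we have $u\asymp u(x)$, with the corresponding bounds for its derivatives. Boundary estimates give $|\nabla\bar u|\le Cu(x)/\varepsilon$. Hence $\bar u\ge u(x)/2$ within distance $c\varepsilon$ of $x$, and Harnack's inequality completes the proof of the claim.

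The function $w=u-\bar u\ge0$ vanishes on $\partial B$ and solves $-\Delta w+\lambda w=(\bar u+w)^p-\bar u^p$. Multiplying by $x\cdot\nabla w+\frac{n-2}2w$ gives
$$\frac12\int_{\partial B}(\partial_\nu w)^2\,x\cdot\nu+\lambda\int_Bw^2=\int_BN\Big(\frac{n-2}2\bar u+x\cdot\nabla\bar u\Big),$$
where $N=(\bar u+w)^p-\bar u^p-p\bar u^{p-1}w$. Since $1<p\le2$, we have $0\le N\le\bar u^{p-2}w^2$. Thus $\lambda\int w^2\le C\sqrt\lambda\int w^2$, and $w=0$. ∎

**Proof of Theorem 2, except part (c).** Part (a) follows from Lemma 3.1 and (1.2).

*Step 1: the limit.* We use a logarithmic transformation, as in [NW]. Fix $x_*\notin S$, and put $k=-\varepsilon\log u(x_*)$ and $\psi_\lambda=-\varepsilon\log u-k$. By Lemma 2.1(a), $\psi_\lambda$ converges locally uniformly in $\overline\Omega\setminus S$ to a function $\psi$ that is $1$-Lipschitz for $d$. Extend $\psi$ to $\overline\Omega$.

In a small ball $B(z,\rho)$ with $z\in S$, the function $u$ is a supersolution of the linear equation. Comparison with a multiple of $G(\cdot,x_*)$ gives $u\ge e^{-C\rho/\varepsilon}\min_{\partial B(z,\rho)}u$ there. Hence
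$$\psi_\lambda\le\psi+o(1)\quad\text{uniformly in }\overline\Omega. \tag{3.1}$$
Outside these balls $u\le1$. The maximum principle gives $u\le\sum_zC_zG_{\lambda-1}(\cdot,z)$ there, where $C_z$ is the maximum of $u/G_{\lambda-1}(\cdot,z)$ on $\overline\Omega\cap\partial B(z,\rho)$. Use (2.6) and let $\rho\to0$. We find that $u$ is exponentially small on compact subsets of $\overline\Omega\setminus S$, and that
$$\psi=\min_{z\in S}\{\psi(z)+d(\cdot,z)\}.$$

Choose a minimal subset of $S$ for which this formula holds. Its points satisfy the strict inequalities in (2.1), so each is a strict local minimum of $\psi$. None of them is interior. Indeed, on a small ball $B\subset\Omega$ around such a point, Pohozaev's identity gives
$$\lambda\int_Bu^2\le C\int_{\partial B}(|\nabla u|^2+\lambda u^2)\le C\lambda\max_{\partial B}u^2,$$
and therefore $\psi\ge\min_{\partial B}\psi$ in $B$.

*Step 2: proof of (b).* Suppose that $0\in S\cap\Omega$ is not critical. After a rotation, $\omega_1\ge c>0$ for all $\omega\in D_\psi(x)$ and all $x$ near $0$. For such $\omega$,
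$$\psi(x+te_1)\le\psi(x+s\omega)+|s\omega-te_1|=\psi(x)-t\omega_1+O(t^2).$$
So $\psi$ decreases at rate at least $c$ along $e_1$ near $0$. By Lemma 2.1(b), for large $\lambda$ we have $\partial_1u>0$ on any given compact subset of a punctured neighborhood of $0$.

Fix a small $s$. For $-s<t\le s$, let $\Sigma_t=\{|x'|<s,\ -s<x_1<t\}$ and $x^t=(2t-x_1,x')$. We check that $u(x^t)>u(x)$ on $\partial\Sigma_t\setminus\{x_1=t\}$. On the lateral boundary this follows from $\partial_1u>0$. The same argument applies on the bottom if $x_1^t\le-s/2$. On the rest of the bottom, (3.1) gives $\psi_\lambda(x^t)\le\psi_\lambda(x)-cs/2+o(1)$.

The inequality also holds throughout $\Sigma_t$ when $t$ is close to $-s$. The method of moving planes [BN] now gives $\partial_1u>0$ in $\Sigma_s$. But (1.2) forces a local maximum of $u$ near $0$, a contradiction. ∎

## 4. The linear and the nonlinear problem

From now on $n\in\{3,4,5\}$, so $p\ge7/3$. Let $\mu=o(\varepsilon)$, and let $x$ lie on $\partial\Omega$ or in a fixed compact subset of $\Omega$. With $U=U_{\mu,x}$, $q=\mu^{\frac{n-2}2}$ and $r=|y-x|$, define
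$$W=G*(U^p\mathbf 1_{r\le\varepsilon}),\qquad V=q\min\{G(\cdot,x),\mu^{2-n}\},$$
$$f(y)=\mu^{-\frac{n+2}2}(1+r/\mu)^{-n-1}e^{-3d(y,x)/(2\varepsilon)} .$$
By (2.6), $V\le CU$ and $V^p\le Cf$. We call the sets $\{r\le R\mu\}$, with $R$ fixed, the *cores* of the bubble.

**Lemma 4.1.** *For $R\ge0$,*
$$G*(f\mathbf 1_{r\ge R\mu})\le\frac{C}{1+R}V. \tag{4.1}$$
*Moreover $W\asymp V$, and $W=(1+o(1))U$ on each core. If $x\in\partial\Omega$, then $W=(1+o(1))U\,\Theta(r/\varepsilon)$ for $r\le R\varepsilon$, for each fixed $R$.*

*Proof.* Evaluate (4.1) at a point $z$. If $|z-x|\le\mu$, it follows from $G(z,y)\le C|z-y|^{2-n}$.

Otherwise split the integral according to whether $|z-y|\ge\min\{\varepsilon,|z-x|/2\}$. By (2.7) with $\theta=1/2$, the part where this holds is at most $CqG(z,x)/(1+R)$. The other part is empty unless $|z-x|\ge2R\mu/3$. It is at most
$$Cf(z)|z-x|^2\le C\mu|z-x|^{-1}V(z),$$
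by (2.6). This proves (4.1) and $W\le CV$. Restricting the integral defining $W$ to $r\le\mu$ gives $W\ge cV$.

At scale $\mu$, any limit of $W$ is a decaying solution of $-\Delta W=U^p$ in $\mathbb R^n$, or in a half-space with Neumann condition. So it equals $U$. Where $r/\mu\to\infty$, (4.1) gives $W=(1+o(1))G(\cdot,x)\int_\Omega U^p$. The last assertion follows from (2.5). ∎

A *configuration* is a list $\mathbf x=(\mu_i,x_i)_{i\le m+k}$ with $x_i\in\partial\Omega$ for $i\le m$ and $x_i\in\Omega$ for $i>m$. We require, for a fixed $\sigma>0$,
$$\mu_i\le\varepsilon^{3/2},\qquad|x_i-x_l|\ge\sigma\ \ (i\ne l),\qquad\operatorname{dist}(x_i,\partial\Omega)\ge\sigma\ \ (i>m). \tag{A1}$$
We index the objects above by $i$ and put
$$W=\sum W_i,\qquad V=\sum V_i,\qquad\|\phi\|_*=\sup_\Omega|\phi|/V .$$
On the cores of the $i$-th bubble, $V=(1+o(1))V_i$. By (4.1),
$$\text{if }|g|\le C\textstyle\sum f_i\text{ and }g=o(f_i)\text{ on the cores of each bubble, then }\|G*g\|_*\to0 . \tag{4.2}$$

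Let $T_i=T_{x_i}\partial\Omega$ for $i\le m$ and $T_i=\mathbb R^n$ for $i>m$. We regard $\zeta=(\zeta_0,\zeta')\in\mathbb R\times T_i$ as the tangent vector that moves $\log\mu_i$ with speed $\zeta_0$ and $x_i$ with velocity $\mu_i\zeta'$. Let $z_i[\zeta]=\partial_\zeta U_i$. Fix a smooth radial cutoff $\chi\ge0$, equal to $1$ on $B_{1/2}$ and supported in $B_1$, and set
$$Z_i[\zeta]=\chi\Big(\frac{\cdot-x_i}{\mu_i}\Big)U_i^{p-1}z_i[\zeta].$$
We shall solve, for $u$ and $c_i\in\mathbb R\times T_i$,
$$u=G*\Big(u^p+\sum_iZ_i[c_i]\Big),\qquad\int_\Omega Z_i[\zeta](u-U_i)=0\quad\text{for all }i,\zeta . \tag{4.3}$$

**Lemma 4.2.** *For large $\lambda$, the operator*
$$\mathcal T(\phi,c)=\Big(\phi-G*\big(pW^{p-1}\phi+\textstyle\sum Z_i[c_i]\big),\ \big(\int_\Omega Z_i[\cdot]\,\phi\big)_i\Big)$$
*is invertible on $C(\overline\Omega)\times\prod_i(\mathbb R\times T_i)$. Its inverse is uniformly bounded in the norm $\|\phi\|_*+|c|$.*

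*Proof.* The operator is a compact perturbation of the identity, so it suffices to prove the a priori bound. Suppose $\|\phi\|_*+|c|=1$ and $\mathcal T(\phi,c)\to0$.

Rescale by $\mu_i$ around $x_i$, and reflect the limit evenly if $i\le m$. Then $\phi$ converges locally uniformly to $\tilde\phi$, with $|\tilde\phi|\le CU$ and
$$-\Delta\tilde\phi-pU^{p-1}\tilde\phi=Z[c_i]\quad\text{in }\mathbb R^n .$$
Testing with $z[c_i]$ shows that the limit of $c_i$ is zero. The kernel of the linearized operator is spanned by the derivatives of $U$ in its parameters [BE]. By evenness when $i\le m$, we get $\tilde\phi=z[\zeta]$ with $\zeta\in\mathbb R\times T_i$. The orthogonality conditions give $\zeta=0$.

Thus $\phi=o(V)$ on all cores, and (4.2) yields $\|\phi\|_*\to0$. This is a contradiction. ∎

**Proposition 4.3.** *For large $\lambda$, Problem (4.3) has a solution with*
$$u=(1+o(1))W\ \text{ uniformly in }\Omega,\qquad c=o(1).$$
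*It is unique in a fixed small ball for the norm $\|u-W\|_*+|c|$, and it is of class $C^1$ in $\mathbf x$.*

*Proof.* Put $u=W+\phi$. By Lemma 4.1 and (4.2),
$$\Big\|G*\Big(W^p-\sum U_i^p\mathbf 1_{B(x_i,\varepsilon)}\Big)\Big\|_*=o(1),\qquad\int_\Omega Z_i[\zeta](W-U_i)=o(|\zeta|).$$
Since $W\asymp V$ and $G*V^p\le CV$, the map
$$\phi\mapsto G*\big((W+\phi)^p-W^p-pW^{p-1}\phi\big)$$
has Lipschitz constant $O(\rho)$ on $\{\|\phi\|_*\le\rho\}$, for small $\rho$. Lemma 4.2 and the contraction principle give existence and uniqueness. The implicit function theorem, applied to (4.3), gives the $C^1$ dependence. ∎

In particular $u>0$ and $u-\sum U_i\to0$ in $L^{p+1}$. If $c=0$, then $u$ solves (1.1).

## 5. The reduced equations

Take coordinates centered at $x_i$. If $i>m$, let $Y_\zeta=\zeta_0y+\mu_i\zeta'$. If $i\le m$, write $\Omega$ locally as $\{y_n>g(y')\}$ with $g(0)=0$ and $\nabla g(0)=0$, and let
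$$Y_\zeta=\zeta_0y+\mu_i\big(\zeta'+(b\cdot y')e_n-y_nb\big),\qquad b=D^2g(0)\zeta' .$$
The added term is a rotation that makes $Y_\zeta$ tangent to $\partial\Omega$ up to a quadratic error. Put $\Lambda_\zeta u=Y_\zeta\cdot\nabla u+\frac{n-2}2\zeta_0u$, so that $\Lambda_\zeta U_i=-z_i[\zeta]$. Define $\Pi_i=(\Pi_{i0},\Pi_i')\in\mathbb R\times T_i$ and $F$ by
$$\Pi_i\cdot\zeta=-\int_\Omega Z_i[c_i]\,\Lambda_\zeta u,\qquad F(\mathbf x)=\int_\Omega\mathcal L(u),\qquad\mathcal L(u)=\frac{|\nabla u|^2+\lambda u^2}2-\frac{u^{p+1}}{p+1}.$$

**Lemma 5.1.** *For large $\lambda$, $\Pi_i=0$ if and only if $c_i=0$. If $\Pi_i\ne0$, then $F$ has negative derivative in the direction $-\Pi_i$.*

*Proof.* The form $\langle c,\zeta\rangle=\int_\Omega Z_i[c]z_i[\zeta]$ converges to a positive definite form. After rescaling, $u\to U$ in $C^1$ on the cores, so
$$\Pi_i\cdot\zeta=\langle c_i,\zeta\rangle+o(|c_i||\zeta|).$$
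For $\zeta\in\mathbb R\times T_i$ we have $\partial_\zeta F=\sum_l\int Z_l[c_l]\,\partial_\zeta u$. Differentiate the constraints in (4.3). The terms with $l\ne i$ vanish. Since $u-U_i=o(U_i)$ on the cores, the remaining term is also $\langle c_i,\zeta\rangle+o(|c_i||\zeta|)$. Hence $|\Pi_i|\asymp|c_i|$ and $\partial_\zeta F=\Pi_i\cdot\zeta+o(|\Pi_i||\zeta|)$. ∎

Let $L(\mu)=\lambda\int_{\mathbb R^n}U^2\Theta(r/\varepsilon)^2$. For $n=3,4,5$ respectively,
$$L(\mu)=(2\pi\alpha_3^2+o(1))\frac\mu\varepsilon,\qquad L(\mu)\asymp\frac{\mu^2}{\varepsilon^2}\log\frac\varepsilon\mu,\qquad L(\mu)\asymp\frac{\mu^2}{\varepsilon^2}. \tag{5.1}$$
Let $I(\mu)=\mu\log(\varepsilon/\mu)$ if $n=3$, and $I(\mu)=\mu$ if $n=4,5$.

**Lemma 5.2 (boundary bubbles).** *Let $x\in\partial\Omega$, $\mu=o(\varepsilon)$ and $c=o(1)$. Suppose that in $\Omega\cap B(x,2s)$, with $s$ small and fixed,*
$$-\Delta u+\lambda u=u^p+Z[c],\qquad u=(1+o(1))W_{\mu,x},$$
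*and that $\partial_\nu u=0$ on $\partial\Omega$. Then*
$$\Pi_0=\big(\tfrac12+o(1)\big)L(\mu)-\big(b_nH(x)+o(1)\big)I(\mu),\qquad\Pi'=-\mu I(\mu)\big(b_n\nabla H(x)+o(1)\big),$$
*where $b_n>0$ and $b_3=\pi\alpha_3^2/2$.*

*Proof.* Lemma 4.1 and elliptic estimates give $|\nabla u|\le Cu/\min\{\mu+r,\varepsilon\}$. Hence
$$|\mathcal L(u)|\le Cq^2(\mu+r)^{2-2n}e^{-r/\varepsilon}. \tag{5.2}$$
They also give, for $r=o(\varepsilon)$,
$$\mathcal L(u)=\frac{\alpha_n^2(n-2)^2}2\,q^2\frac{r^2-\mu^2}{(\mu^2+r^2)^n}+o\big(q^2(\mu+r)^{2-2n}\big). \tag{5.3}$$
Multiply the equation by $\Lambda_\zeta u$ and integrate over $\Omega\cap B$, where $B=B(x,s)$. With $|\zeta|_\mu=|\zeta_0|+\mu|\zeta'|$, we obtain
$$\Pi\cdot\zeta=\zeta_0\lambda\int_{\Omega\cap B}u^2-\int_{\partial\Omega\cap B}\mathcal L(u)\,Y_\zeta\cdot\nu+O\big(|\zeta|_\mu\,q^2e^{-s/(2\varepsilon)}\big).$$
By Lemma 4.1 and (2.6), $\lambda\int_{\Omega\cap B}u^2=(\frac12+o(1))L(\mu)$.

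On the boundary, $\nu\,dS=(\nabla g,-1)\,dy'$, and so
$$Y_\zeta\cdot\nu\,dS=\Big(\tfrac12D^2(\zeta_0g+\mu\partial_{\zeta'}g)(0)[y',y']+O(|\zeta|_\mu|y'|^3)\Big)dy' .$$
The mean of this quadratic form over the unit sphere of $\mathbb R^{n-1}$ is $\frac12(\zeta_0H+\mu\zeta'\cdot\nabla H)$.

Let $t\to0$ slowly. By (5.2), the cubic term and the region $r\ge t\varepsilon$ contribute $o(|\zeta|_\mu I(\mu))$. On $r\le t\varepsilon$ we use (5.3). For $n=3$, the integral of its main term against $\frac12|y'|^2$ is $(\frac\pi2\alpha_3^2+o(1))I(\mu)$. For $n=4,5$ it is $(b_n+o(1))\mu$, where $b_n$ is a positive multiple of
$$\int_0^\infty\frac{(r^2-1)r^n}{(1+r^2)^n}\,dr=\int_1^\infty\frac{(r^2-1)(r^n-r^{n-4})}{(1+r^2)^n}\,dr>0 .\qquad∎$$

For a configuration, put
$$\tau_i=\varepsilon\log(1/q_i),\qquad\psi_{\mathbf x}=\min_{j\le m}\{\tau_j+d(\cdot,x_j)\}.$$
By (2.6), $V_i=e^{-(\tau_i+d(\cdot,x_i)+o(1))/\varepsilon}$ away from $x_i$. We call $\mathbf x$ *admissible* if (A1) holds, $\tau_i\le1/\sigma$ for all $i$, and
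$$\begin{aligned}\tau_l+d(x_l,x_i)&\ge\tau_i+\sigma&&\text{for }i\le m,\ l\ne i,\\ \tau_l+d(x_l,x_i)&\ge\psi_{\mathbf x}(x_i)+\sigma&&\text{for }i,l>m,\ l\ne i,\end{aligned} \tag{A2}$$
$$|\tau_i-\gamma\psi_{\mathbf x}(x_i)|\le\sigma/10\qquad\text{for }i>m. \tag{A3}$$
By (A2), $u=(1+o(1))W_i$ in a fixed ball around each boundary point $x_i$. So Lemma 5.2 applies to every $i\le m$.

**Lemma 5.3 (interior bubbles).** *Consider admissible configurations with $\lambda\to\infty$, such that all $x_l$ and $\tau_l$ converge. Let $\psi=\lim\psi_{\mathbf x}$. Fix $i>m$, and let $\xi=\lim x_i$ and $\tau=\lim\tau_i$.*

*(a) If $\tau\ne\gamma\psi(\xi)$, then $\Pi_{i0}$ has the sign of $\gamma\psi(\xi)-\tau$ for large $\lambda$.*

*(b) There are numbers $\kappa>0$, depending on $\lambda$, such that $\operatorname{dist}(-\Pi_i'/\kappa,\operatorname{conv}D_\psi(\xi))\to0$.*

*Proof.* We drop the index $i$. Put $\delta_*=e^{-\psi(\xi)/\varepsilon}$, and call a quantity *negligible* if it is $O(e^{-c/\varepsilon}\delta_*)$ for some $c>0$.

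Let $\beta=\frac12,1,\frac12$ for $n=3,4,5$, so that $\mu^\beta=q^{1/\gamma}$. Since $\psi(\xi)\ge\sigma$, (A3) gives $\mu^\beta=\delta_*^{\,t}$ with $|t-1|\le\frac1{10}+o(1)$. Also $\frac{n-2}8\le\frac34\beta$ and $\frac{n+5}8\ge\frac98\beta$. Therefore
$$\mu^{\frac{n-2}8}\ge\delta_*^{9/10},\qquad\text{while }\ \mu^{\frac{n+5}8},\ \ q^p,\ \ qe^{-\sigma/(2\varepsilon)}\ \text{ are negligible.} \tag{5.4}$$
Let $s=\sigma/10$ and $r_0=\mu^{3/8}$. By (A2),
$$\sum_{l\ne i}V_l=e^{-(\psi+o(1))/\varepsilon}\quad\text{on }B(x,s),$$
and the $p$-th power of this sum is negligible there. On $B(x,r_0)$ we have $U\ge c\mu^{(n-2)/8}$, so $u\asymp U$ by (5.4).

*Splitting the solution.* Let $\chi_0=\chi((\cdot-x)/r_0)$ and
$$\varrho=u^p+\sum_lZ_l[c_l],\qquad\varrho_0=\chi_0u^p+Z[c],\qquad v=\Gamma*\varrho_0,\qquad h=u-v .$$
Since $c=o(1)$, we have $\varrho\asymp u^p$, $\varrho_0\ge0$ and $M:=\int\varrho_0\asymp q$. Also $v\asymp U$ on $B(x,\varepsilon)$ and $v\le Cq\Gamma(\cdot-x)$ outside. By (5.1),
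$$\lambda\int_{\mathbb R^n}v^2\asymp L(\mu)=q\,e^{-(\tau/\gamma+o(1))/\varepsilon}. \tag{5.5}$$
Write $h=h_0+h_1+h_2$, where
$$h_0=G*(\varrho\mathbf 1_{\Omega\setminus B(x,s)}),\qquad h_1=G*\big((1-\chi_0)u^p\mathbf 1_{B(x,s)}\big),\qquad h_2=(G-\Gamma)*\varrho_0 .$$

On $B(x,r_0)$, the bound $G+|\nabla G|\le C|y-z|^{1-n}$ shows that $h_1$ and $\nabla h_1$ are bounded by $Cq^pr_0^{-n-1}=C\mu^{(n+5)/8}$ plus a negligible term. By (2.6) and the maximum principle in $B(x,\sigma)$, $G-\Gamma$ and its gradient are $O(e^{-\sigma/(2\varepsilon)})$ on $B(x,s)\times B(x,s)$. Hence $h_1$, $h_2$ and their gradients are negligible on $B(x,r_0)$.

The function $h_0$ is positive and solves $\Delta h_0=\lambda h_0$ in $B(x,s)$. By Lemma 4.1,
$$c\sum_{j\le m}V_j\le h_0\le C\sum_{l\ne i}V_l+Cq^p .$$
So $-\varepsilon\log h_0\to\psi$ uniformly near $\xi$, and Lemma 2.1(b) applies. Since $r_0=o(\varepsilon)$, on $B(x,r_0)$ we obtain
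$$h=(1+o(1))h_0(x),\qquad\operatorname{dist}\Big(\frac{\varepsilon\nabla h}{h_0(x)},\operatorname{conv}D_\psi(\xi)\Big)\to0 . \tag{5.6}$$

*The Pohozaev identities.* Integration by parts gives
$$\int\varrho_0\Lambda_\zeta v=-\zeta_0\lambda\int_{\mathbb R^n}v^2,\qquad\int\chi_0u^p\Lambda_\zeta u=-\int\frac{u^{p+1}}{p+1}\,Y_\zeta\cdot\nabla\chi_0 .$$
The last integral is $O(|\zeta|_\mu\,\mu^nr_0^{-n-1})=O(|\zeta|_\mu\,q\mu^{(n+5)/8})$. Therefore
$$\Pi\cdot\zeta=\zeta_0\lambda\int_{\mathbb R^n}v^2-\int\varrho_0\Lambda_\zeta h+o\big(|\zeta|_\mu Mh_0(x)\big).$$
By (5.6),
$$\Pi_0=\lambda\int_{\mathbb R^n}v^2-\Big(\frac{n-2}2+o(1)\Big)Mh_0(x).$$
Since $Mh_0(x)=qe^{-(\psi(\xi)+o(1))/\varepsilon}$, part (a) follows from (5.5). Part (b) follows from (5.6), with $\kappa=\mu Mh_0(x)/\varepsilon$. ∎

## 6. Final argument

Fix a small $\delta>0$. For a boundary bubble attached to a weight $a$, we use the scale interval
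$$|\tau-a|\le\delta\ \text{ if }n=3,\qquad\varepsilon^3\le\mu\le\varepsilon^{3/2}\ \text{ if }n=4,5 . \tag{6.1}$$
Suppose $H(x)$ is positive and bounded away from zero, and $|a(x)-a|\le\delta/2$. Then Lemma 5.2 and (5.1) show that $\Pi_0>0$ at the largest value of $\mu$ in (6.1), and $\Pi_0<0$ at the smallest.

For an interior bubble we use
$$|\tau-\gamma\ell|\le\sigma/20, \tag{6.2}$$
where $\ell$ is chosen with $\gamma|\ell-\psi_{\mathbf x}(x)|\le\sigma/40$. Then (A3) holds, and Lemma 5.3(a) gives the same signs at the two endpoints.

**Proof of Theorem 3.** Consider the limit data $x_j=P_j$, $\tau_j=a_j$, $x_{m+l}=\xi_l$, $\tau_{m+l}=\gamma\psi(\xi_l)$. By (2.1) and (2.2), they satisfy (A2), the separation conditions in (A1) and the bound on $\tau_i$, with $2\sigma$ in place of $\sigma$, for some $\sigma>0$.

We choose the remaining parameters in order.

- Take $\rho\ll\sigma$ such that $\xi_l$ is the only critical point of $\psi$ in $\overline B(\xi_l,\rho)$. Let $X_l$ be a field on $\partial B(\xi_l,\rho)$ defining its index.
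- Take $\delta\ll\sigma$ such that $X_l\cdot\omega>0$ for $\omega\in D_\psi$ remains true when the sources and weights move by at most $\delta$.
- Take a closed disc $\Delta_j\subset\partial\Omega\cap B(P_j,\delta)$ around $P_j$, in which $P_j$ is the only critical point of $H$ and $|a(\cdot)-a_j|\le\delta/2$.

Let $\mathcal N$ be the product of the discs $\Delta_j$, the balls $\overline B(\xi_l,\rho)$, the intervals (6.1) with $a=a_j$, and the intervals (6.2) with $\ell=\psi(\xi_l)$. For large $\lambda$ all configurations in $\mathcal N$ are admissible.

On the faces of the intervals, $\Pi_{i0}$ has the signs found above. On the face $x_j\in\partial\Delta_j$, Lemma 5.2 gives $\Pi_j'\cdot\nabla H<0$. On the face $x_{m+l}\in\partial B(\xi_l,\rho)$, Lemma 5.3(b) gives $\Pi_{m+l}'\cdot X_l<0$.

Thus $\Pi$ is linearly homotopic, without zeros on $\partial\mathcal N$, to a product map. Up to sign, its degree is the product of the indices of the points $P_j$ and $\xi_l$, which is not zero. So $\Pi$ vanishes somewhere in $\mathcal N$, and Lemma 5.1 gives a solution of (1.1).

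At these zeros, Lemma 5.2 forces $x_j\to P_j$ and $\tau_j\to a_j$. Lemma 5.3 then forces $x_{m+l}\to\xi_l$ and $\tau_{m+l}\to\gamma\psi(\xi_l)$. ∎

**Proof of Theorem 1(b).** The critical points of $H$ need not be isolated here, so we use the function $F$. Let $a_+$ and $a_-$ be the weights at maximum and minimum points of $H$; the latter is used only in Cases 2 and 3.

*Case 1.* Consider the configurations $(\mu_1,P)$, $(\mu_1,-P)$, $(\mu_3,0)$. They satisfy (A1) and (A2) for a suitable fixed $\sigma$ when $\tau_1$ is near $a_+$ and $\tau_3$ is near $\gamma(a_++d(0,P))$.

Take $\delta\ll\sigma$. Let $P$ range over $N_+=\{H\ge h_+\}$, where $h_+>0$ is a regular value of $H$ so close to $\max H$ that $|a(\cdot)-a_+|\le\delta/2$ on $N_+$. If $H$ is constant, let $N_+=\partial\Omega$. Let $\mu_1$ range over (6.1) with $a=a_+$. Let $\mu_3$ range over (6.2), where $\ell(P)$ is a smooth approximation of $a_++d(0,P)$. These conditions define a compact set $\mathcal N$ of admissible configurations.

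By uniqueness in Proposition 4.3, $u$ is even. So $\Pi_3'=0$, and $\Pi_2$ is the mirror image of $\Pi_1$. For $\eta>0$, the field
$$\mathcal X=-(\eta\Pi_1,\eta\Pi_2,\Pi_3) \tag{6.3}$$
is therefore tangent to the symmetric configurations.

By Lemma 5.2 and the signs above, $\mathcal X$ points strictly into $\mathcal N$ on the faces defined by $P$ and $\mu_1$. The faces defined by $\mu_3$ move with $P$. For fixed $\lambda$, the field points strictly inward there too, provided $\eta$ is small. At a minimum point of $F$ on $\mathcal N$, Lemma 5.1 now gives $\Pi=0$.

*Cases 2 and 3.* If $H$ is constant, then $\Omega$ is a ball by Alexandrov's theorem, and Case 1 applies. Otherwise, let $P$ be near the maximum set of $H$ and $Q$ near the minimum set. By hypothesis $|a_+-a_-|<|P-Q|$. So there is a unique $\xi(P,Q)\in[P,Q]$ with
$$a_++|\xi-P|=a_-+|\xi-Q|=:\ell(P,Q).$$
It depends smoothly on $(P,Q)$. By strict convexity, it stays in a compact subset of $\Omega$.

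Fix $\sigma$ for this compact family of limit data, and take $\delta\ll\rho\ll\sigma$. Choose regular values $h_-<h_+$ so close to the extreme values of $H$ that $|a(\cdot)-a_\pm|\le\delta/2$ on
$$N_+=\{H\ge h_+\},\qquad N_-=\{H\le h_-\}.$$
Let $\mathcal N$ consist of the configurations with $x_1=P\in N_+$, $x_2=Q\in N_-$, scales in (6.1) and (6.2), and
$$x_3=\xi(P,Q)+te+y,\qquad e=\frac{P-Q}{|P-Q|},\quad y\perp e,\quad|t|\le\rho,\quad|y|\le\rho .$$
These configurations are admissible, and (2.3) holds for $\psi_{\mathbf x}$.

Suppose $\Pi$ has no zero in $\mathcal N$. By Lemma 5.1, $F$ strictly decreases along the field (6.3). By Lemmas 5.2 and 5.3, this field is transversal to every face of $\mathcal N$ when $\eta$ is small. It points outward on
$$\mathcal N^-=\{Q\in\partial N_-\}\cup\{|t|=\rho\},$$
and inward on the other faces. These strict inequalities persist for a smooth approximation of the field.

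Every orbit then leaves $\mathcal N$ through $\mathcal N^-$ in bounded time, and the exit time is continuous. Hence $\mathcal N^-$ is a deformation retract of $\mathcal N$; this is Ważewski's principle. On the other hand, the pair $(\mathcal N,\mathcal N^-)$ is homotopy equivalent to
$$N_+\times(N_-,\partial N_-)\times([-1,1],\{\pm1\}).$$
Its homology with $\mathbb Z_2$ coefficients is nonzero, by the Künneth formula. This contradiction shows that $\Pi$ has a zero.

In all cases, Lemma 5.1 and Proposition 4.3 give a solution of the stated form. ∎

**Proof of Theorem 2(c).** Fix a small $s$ such that, in $\overline\Omega\cap B(P,2s)$, the point $P$ is the only point of $S$ and $\psi=\psi(P)+d(\cdot,P)$.

Rescale $u$ at a point where it attains its maximum in this ball. The limit is a finite energy solution of $\Delta v-\kappa v+v^p=0$, with $\kappa\ge0$, in $\mathbb R^n$ or in a half-space with Neumann condition. Pohozaev's identity gives $\kappa=0$, so $v$ is a bubble [CGS]. Since $m_P=E/2$, it is a half-bubble, and it exhausts the mass at $P$.

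Thus there are $x\in\partial\Omega$ with $x\to P$, and $\mu=o(\varepsilon)$, such that $u=(1+o(1))U_{\mu,x}$ on the cores. By small energy regularity, $r^2u^{p-1}$ is as small as we wish on $\{R\mu\le r\le s\}$, provided $R$ is large.

We use a barrier of the kind employed in [DHR]. Let $G_0=G(\cdot,x)$ and $\theta=9/10$. By (2.5), $|\nabla G_0|\ge cG_0/r$ for $r\le\varepsilon$. Hence
$$(-\Delta+\lambda)G_0^\theta=(1-\theta)\Big(\lambda+\theta\frac{|\nabla G_0|^2}{G_0^2}\Big)G_0^\theta\ge\frac c{r^2}G_0^\theta .$$
So the maximum of $u/G_0^\theta$ on $\{R\mu\le r\le s\}$ is attained at $r=R\mu$ or at $r=s$. The second alternative is impossible, because away from $P$
$$-\varepsilon\log(u/G_0^\theta)=k+\psi(P)+(1-\theta)d(\cdot,P)+o(1).$$
Therefore $u\le Cq^{-1}(q^2G_0)^\theta$ on that set, and (2.6) gives $u^p\le Cf$ in $B(x,s)$. By (4.2),
$$G*(u^p\mathbf 1_{B(x,s)})=(1+o(1))W_{\mu,x}.$$

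The remainder $u-G*(u^p\mathbf 1_{B(x,s)})$ is nonnegative and solves the linear Neumann problem in $B(x,s)$. It is thus at most $\max_{r=s}u$, which is $o(u)$ on $B(x,s/2)$ by (3.1). Hence $u=(1+o(1))W_{\mu,x}$ on $B(x,s/2)$, and in particular $k+\psi(P)=\varepsilon\log(1/q)+o(1)$.

Lemma 5.2 with $c=0$ now gives $\nabla H(P)=0$ and
$$\big(\tfrac12+o(1)\big)L(\mu)=\big(b_nH(P)+o(1)\big)I(\mu).$$
So $H(P)\ge0$. If $H(P)>0$, then (5.1) yields $\varepsilon\log(1/q)\to a(P)$. ∎
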